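\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{remark}[pro]{Remark}
\newtheorem{defi}[pro]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\ep{\varepsilon}
\def\bb{{\bar\beta}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ent}{Ent}

\title{1D Inverse-Square Spin Chains and the Renormalized Stiffness:
Disorder at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the classical $O(N)$ chain, $N\ge2$, with couplings $|x-y|^{-2}$.
Kosterlitz predicted in 1976 that it is disordered at every positive temperature,
with a correlation length that grows exponentially in the inverse temperature
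$\beta$. We prove this prediction.

As Sandier and Serfaty did for the one-dimensional log gas, we embed the line in the
plane, where the energy is local. The cost of a slow rotation of the spins is then
controlled by the squared modulus of their harmonic extension, so that the chain
becomes softer as it loses its order.

It follows that for all $N\ge2$ and all $\beta$ there is a single Gibbs measure, whose
two-point function is of order $|x|^{-2}$. As $\beta\to\infty$, the susceptibility is
$\exp\big((1+o(1))\pi^2\beta/(N-1)\big)$, and the two-point function at distance
$e^{\beta t}$ tends to $\big(1-(N-1)t/\pi^2\big)_+$.
\end{abstract}

\section{Introduction}

In \cite{ss}, Sandier and Serfaty analyzed the one-dimensional log gas by regarding the
line as a subset of the plane. The nonlocal energy of the gas, which is an $H^{1/2}$
norm, then turns into a Dirichlet integral, and can be cut off and estimated region by
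region.

Here we bring this idea to a different problem, the phase diagram of the classical
$O(N)$ chain with inverse-square interaction. The chain is described by the laws
\begin{equation}\label{law}
d\mu_\Lambda^\tau(s)=\frac1{Z_\Lambda^\tau}\,e^{-\beta H_\Lambda(s)}\prod_{x\in\Lambda}ds_x,
\end{equation}
where $\Lambda\subset\Z$ is finite, $ds_x$ is the uniform measure on the unit sphere of
$\R^N$, and
\begin{equation}\label{ham}
H_\Lambda(s)=-\sum_{\substack{x<y\\ \{x,y\}\cap\Lambda\neq\emptyset}}
\frac{s_x\cdot s_y}{(x-y)^2}.
\end{equation}
Outside $\Lambda$ we set $s_y=\tau_y$. The boundary condition $\tau$ is any family of
vectors with $|\tau_y|\le1$, and $\tau=0$ is the free boundary condition. We always
assume $N\ge2$ and $\beta>0$.

The exponent $2$ is the borderline one. With couplings $|x-y|^{-\alpha}$, the chain
orders at low temperature if $1<\alpha<2$ \cite{fils}, and has a unique Gibbs measure if
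$\alpha>2$, cf. \cite{ge}. At $\alpha=2$ the Ising chain orders \cite{fs82}, with a jump
of the magnetization \cite{th,accn}. For $N\ge2$, Simon \cite{si} showed that all Gibbs
measures are rotation invariant. This leaves room for a transition: the two-dimensional
XY model has the same property, and yet has a phase of infinite susceptibility
\cite{fs81}.

Kosterlitz \cite{ko} predicted, by a renormalization group computation, that the chain
\eqref{ham} has no such phase, and that the logarithm of its correlation length is
proportional to $\beta/(N-1)$ at low temperature. This is the one-dimensional
counterpart of Polyakov's scenario \cite{po} for planar models with $N\ge3$. The case
$N=2$ has a second motivation. It is a discrete-time version of the
Ambegaokar--Eckern--Sch\"on model of a tunnel junction \cite{aes}, where the question is
whether Coulomb blockade persists at large conductance. A transition was proposed in
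\cite{bs}, while later work \cite{hz,lz} supports Kosterlitz's picture.

The rigorous results known to us are the following. Messager, Miracle-Sol\'e and Ruiz
\cite{mmr} obtained upper bounds on the correlations, which are not summable at low
temperature. For $N=2$, Simon's theorem and \cite{bfl} give uniqueness among
translation invariant Gibbs measures. Spohn and Zwerger \cite{sz} proved, for $N\le4$,
that the two-point function decays like the interaction throughout the high temperature
phase, in which the susceptibility is finite. Whether this phase covers all temperatures
has, to our knowledge, remained open for every $N\ge2$. In the other direction, the
infrared bound of \cite{fils} shows that the logarithm of the susceptibility is at least
$(1-o(1))\pi^2\beta/N$.

Our point of departure is that \eqref{ham} is, up to a constant, a discrete $H^{1/2}$
norm of $s$, like the energy in \cite{ss}. We therefore extend $s$ to a harmonic function
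$U$ on the half-plane. Although the spins have length one, $|U|$ may be small far from
the line, and the cost of rotating the spins by a slowly varying angle $F$ is bounded by
the local quantity $\int|\nabla F|^2|U|^2$. Thus spin waves destroy order, and the loss
of order makes spin waves cheaper. Iterating this, we obtain:
\begin{itemize}
\item uniqueness of the Gibbs measure and decay of the two-point function like
$|x|^{-2}$, for all $N\ge2$ and all $\beta$, cf. Theorem~\ref{main1};
\item the limiting profile of the two-point function at low temperature, and the exact
growth rate $\pi^2/(N-1)$ of the susceptibility, cf. Theorem~\ref{main2}.
\end{itemize}

Several ingredients come from elsewhere. The harmonic extension goes back to \cite{mo},
see also \cite{cs}. Garban \cite{ga} used it for the integer-valued Gaussian chain, and
it underlies the field theory of \cite{lz}. The idea that an inverse-square coupling is
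multiplied at large scales by the squared magnetization is due to Thouless \cite{th}, and
was made rigorous for percolation and for Ising spins in \cite{an,accn}. We use Mermin's
inequality \cite{me}, Pfister's pair of opposite rotations \cite{pf}, and the bounded
boundary energy argument of \cite{blp}. Our lower bound is modeled on the link between
martingales and mean curvature flow found by Soner and Touzi \cite{st}.

Two points need care. First, Ginibre's inequalities are not at our disposal for general
$N$. We replace them by estimates that are uniform in the boundary condition, and which
can therefore be iterated. Second, Gaussian domination allows fluctuations in $N$
directions, whereas the correct constant counts only $N-1$. We have to show that the
radial direction does not contribute.

The remainder of this introduction presents the Gibbs measures, the block spins and the
renormalized stiffness. We then state a lower and an upper bound on the block spins, and
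finally the main results.

\subsection{The Gibbs measures and our notation}

A Gibbs measure is a law on spin configurations whose conditional law in each finite
$\Lambda$, given the spins $\tau$ outside, is $\mu_\Lambda^\tau$. We use the following
facts, cf. \cite[Chapters 4 and 7]{ge}. Weak limit points of \eqref{law} as
$\Lambda\uparrow\Z$ are Gibbs measures. Every Gibbs measure is a mixture of extremal
ones. Distinct extremal measures are mutually singular, and each of them is the weak
limit of $\mu^\tau_{[-n,n]}$ for some $\tau$.

We write $\la\cdot\ra$ and $\|\cdot\|_p$ for the expectation and the $L^p$ norm under
the measure at hand. The letters $C,c$ denote positive constants that depend only on $N$.

We call \emph{torus state} a weak limit point, as $n\to\infty$, of the chain on
$\Z/2n\Z$ with couplings $\sum_{j\in\Z}(x-y+2nj)^{-2}$. Torus states exist by
compactness, and are translation invariant Gibbs measures. For a finitely supported
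$g:\Z\to\R$ with $\sum g_x=0$, let $\hat g(k)=\sum g_xe^{-ikx}$ and
\[
\mathcal E(g)=\int_{-\pi}^{\pi}\frac{|\hat g(k)|^2}{\Omega(k)}\,\frac{dk}{2\pi},
\qquad
\Omega(k)=\sum_{x\ne0}\frac{1-\cos kx}{x^2}=\pi|k|-\frac{k^2}2 .
\]
The couplings are reflection positive, and so Gaussian domination holds, see also
\cite{fss,bi}.

\begin{theo}[Fr\"ohlich--Israel--Lieb--Simon \cite{fils}]\label{gd}
In every torus state, for every $g$ as above and every unit vector $e\in\R^N$,
\[
\Big\la\exp\Big(\sum_xg_x\,s_x\cdot e\Big)\Big\ra\le
\exp\Big(\frac{\mathcal E(g)}{2\beta}\Big).
\]
\end{theo}

\subsection{The block spins}

For an interval $I$ of $\Z$ we let $S_I=\sum_{x\in I}s_x$ and $M_I=S_I/|I|$. We measure
the order at a given scale under the worst boundary condition.

\begin{defi}
For integers $n\ge1$ and real $\rho\ge1$, with expectations taken under
$\mu^\tau_{[1,n]}$, we set
\[
A(n)=\sup_\tau\|S_{[1,n]}\|_2,\qquad B(n)=\sup_\tau\big|\la S_{[1,n]}\ra\big|,
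\qquad a(\rho)=\sup_{n\ge\rho}\frac{A(n)}n .
\]
We also set $A(0)=0$.
\end{defi}

Clearly $B(n)\le A(n)\le n$, and $a$ is nonincreasing. Conditioning on the spins outside
$I$ shows that
\begin{equation}\label{cons}
\|S_I\|_2\le A(|I|),\qquad |\la S_I\ra|\le B(|I|)
\end{equation}
under any $\mu_\Lambda^\tau$ with $\Lambda\supset I$ and under any Gibbs measure. These
bounds also hold conditionally on any family of spins outside $I$. In particular $A$ is
subadditive. The following sharper inequality is proved in the appendix.

\begin{lem}[Splitting]\label{split}
For all positive integers $n_1,\dots,n_k$,
\[
A(n_1+\dots+n_k)\le\sum_{i=1}^kB(n_i)+\Big(\sum_{i=1}^kA(n_i)^2\Big)^{1/2}.
\]
\end{lem}

\subsection{The renormalized stiffness}

\begin{defi}
For a finitely supported $f:\Z\to\R$ and a bounded $\sigma:\Z\to\R^N$, the stiffness of
$\sigma$ along $f$ is
\[
W_f(\sigma)=\sum_{x<y}\frac{(f(x)-f(y))^2}{(x-y)^2}\,\sigma_x\cdot\sigma_y .
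\]
\end{defi}

If each spin $s_x$ is rotated by the angle $\ep f(x)$ in a fixed plane of $\R^N$, the
second derivative of the energy at $\ep=0$ is $W_f(\sigma)$, where $\sigma$ is the
projection of $s$ on that plane.

We now place $\Z$ on the boundary of the half-plane $\HH=\{z=w+i\eta:\eta>0\}$. We regard
$\sigma$ as a function on $\R$, equal to $\sigma_j$ on $[j-\frac12,j+\frac12)$, and let
\[
U_\sigma(w+i\eta)=\int_\R P_\eta(w-x)\,\sigma(x)\,dx,\qquad
P_\eta(x)=\frac{\eta}{\pi(x^2+\eta^2)},
\]
be its harmonic extension. It is an average of $\sigma$ at scale $\eta$ around $w$.

The angle of rotation will also be defined in the plane. Fix a smooth nonincreasing
function $\varphi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For
$r,\ell\ge1$ let
\begin{equation}\label{defF}
F(z)=\frac1\ell\int_0^\ell\varphi\big(e^{-v}|z|/r\big)\,dv,\qquad f=F|_\R,\qquad
R=2e^\ell r .
\end{equation}
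Then $F=1$ for $|z|\le r$ and $F=0$ for $|z|\ge R$. Moreover
\begin{equation}\label{gradF}
|z|\,|\nabla F(z)|=\frac1\ell\Big(\varphi\big(e^{-\ell}|z|/r\big)-\varphi\big(|z|/r\big)\Big).
\end{equation}
The difference in parentheses lies in $[0,1]$, and its integral against $d|z|/|z|$ is
$\ell$. Hence
\begin{equation}\label{cap}
|\nabla F(z)|\le\frac1{|z|},\qquad \int_\HH|\nabla F|^2\le\frac\pi\ell .
\end{equation}
The next lemma, also proved in the appendix, is the basis of our upper bounds.

\begin{lem}[Localization in the plane]\label{loc}
If $\sigma$ is finitely supported and $|\sigma|\le1$, then
\[
W_f(\sigma)\le\pi\int_\HH|\nabla F|^2\,|U_\sigma|^2+\frac Cr .
\]
\end{lem}

\subsection{Link between the block spins and the temperature}

Heuristically, if block spins of size $r$ have length $m$, then Lemma~\ref{loc} gives a
stiffness of about $\pi^2m^2/\ell$. Between the scales $r$ and $e^\ell r$, their direction
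should then fluctuate with variance $\ell/(\pi^2\beta m^2)$ along each of the $N-1$
tangent directions. This lowers $m^2$ by $(N-1)\ell/(\pi^2\beta)$. We are led to define
\[
u(t)=1-\frac{(N-1)t}{\pi^2},\qquad t_*=\frac{\pi^2}{N-1},
\]
and to let $n_\beta(t)$ be the largest power of $2$ not exceeding $e^{\beta t}$. The two
theorems below confirm this picture.

\begin{theo}[Lower bound]\label{lower}
Choose a torus state for each $\beta$. For every $t\in[0,t_*)$,
\[
\lim_{\beta\to\infty}\Big\la\big(u(t)-|M_{[1,n_\beta(t)]}|^2\big)_+\Big\ra=0 .
\]
\end{theo}

\begin{theo}[Upper bound]\label{upper}
\

i) For every $\beta>0$ there exists $\Xi\ge1$ such that $A(n)^2\le\Xi\,n$ for all $n$,
and
\begin{equation}\label{xi}
\log\Xi\le\frac{\pi^2\beta}{N-1}+C\sqrt{2+\beta}\,\log(2+\beta).
\end{equation}

ii) For every $t\ge0$ we have $\limsup_{\beta\to\infty}a(n_\beta(t))^2\le u(t)_+$.
\end{theo}

\subsection{Main results}

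Our first result holds at all temperatures.

\begin{theo}[Disorder at every temperature]\label{main1}
For every $N\ge2$ and $\beta>0$ there is exactly one Gibbs measure. Its two-point
function $G_\beta(x)=\la s_0\cdot s_x\ra$ is nonincreasing in $|x|$, and there exist
$c_\beta,C_\beta>0$, depending on $\beta$ and $N$, such that
\begin{equation}\label{decay}
\frac{c_\beta}{x^2}\le G_\beta(x)\le\frac{C_\beta}{x^2}\qquad\text{for all }x\ne0 .
\end{equation}
In particular the susceptibility $\chi_\beta=\sum_xG_\beta(x)$ is finite.
\end{theo}

The second one identifies the scale at which order is lost.

\begin{theo}[Low temperature asymptotics]\label{main2}
For every $N\ge2$ and $t\ge0$,
\[
\lim_{\beta\to\infty}G_\beta\big(\lfloor e^{\beta t}\rfloor\big)
=\Big(1-\frac{(N-1)t}{\pi^2}\Big)_+,
\qquad
\lim_{\beta\to\infty}\frac{\log\chi_\beta}\beta=\frac{\pi^2}{N-1}.
\]
Moreover $|M_{[1,n_\beta(t)]}|^2\to u(t)_+$ in $L^1$.
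\end{theo}

\begin{proof}
By Theorem~\ref{main1}, the Gibbs measure is a torus state. The last assertion therefore
follows from Theorem~\ref{lower}, Theorem~\ref{upper}~ii) and \eqref{cons}. Let
\[
\Gamma_n=\la|M_{[1,n]}|^2\ra=n^{-2}\sum_{1\le x,y\le n}G_\beta(x-y).
\]
Since $G_\beta$ is nonnegative and nonincreasing in $|x|$, for $x\ge1$ we have
$\Gamma_n\ge G_\beta(x)$ if $n\le x$, and $\Gamma_n\le G_\beta(x)+2x/n$ for all $n$. Take
$x=\lfloor e^{\beta t}\rfloor$. Using the first bound with $n=n_\beta(t)$, and the second
with $n=n_\beta(t')$ where $t'\downarrow t$, we obtain the limit of $G_\beta$.

Finally $\chi_\beta=\sup_nn\Gamma_n$. Hence $\chi_\beta\le\Xi$, while
$\chi_\beta\ge n_\beta(t)(u(t)-o(1))$ for each $t<t_*$. We conclude by \eqref{xi}.
\end{proof}

\begin{remark}
Theorem~\ref{upper} and the uniqueness of the Gibbs measure do not use reflection
positivity. They remain true for couplings $j^{-2}+\tilde J_j$ at distance $j$, with
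$\tilde J$ of any sign and $\sum j^2|\tilde J_j|<\infty$, the constants then depending on
$\tilde J$. Indeed such a perturbation adds at most
$\sum_jj^2|\tilde J_j|\sum_x(f(x+1)-f(x))^2\le C/r$ to the stiffness, and a bounded term
to the boundary energy in Section~\ref{secuniq}.
\end{remark}

We do not determine the subexponential factor in $\chi_\beta$, and we do not address the
analyticity of the free energy.

Sections~\ref{seclow} and~\ref{secup} contain the proofs of Theorems~\ref{lower}
and~\ref{upper}, which are independent of each other. Theorem~\ref{main1} is deduced from
Theorem~\ref{upper} in Section~\ref{secmain}. Lemmas~\ref{split} and~\ref{loc} are proved
in the appendix.

\section{Lower bound}\label{seclow}

Throughout this section we work in a torus state.

\subsection{Preliminaries: the covariance inside a block}

Fix $t\ge0$ and $\delta>0$, and let $r=n_\beta(t)$, $n=n_\beta(t+\delta)$ and $q=n/r$.
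Cut $I=[1,n]$ into intervals $I_1,\dots,I_q$ of $r$ sites, and set
\begin{equation}\label{defzeta}
M=M_I,\qquad \zeta_i=M_{I_i}-M,\qquad
\Sigma=\frac1q\sum_{i=1}^q\zeta_i\otimes\zeta_i .
\end{equation}
Note that $\sum_i\zeta_i=0$. The point of the next lemma is that the random matrix
$\Sigma$ is bounded in all directions at once, including those that depend on $M$.

\begin{lem}\label{cov}
We have $\limsup_{\beta\to\infty}\max_i\la|\zeta_i|^3\ra\le C\delta^{3/2}$. Moreover, for
every $\ep>0$, the probability that $\Sigma\le(\delta/\pi^2+\ep)\Id$ tends to $1$ as
$\beta\to\infty$.
\end{lem}

\begin{proof}
We have $\zeta_i=\sum_xg^i_xs_x$ with $g^i=\mathbf 1_{I_i}/r-\mathbf 1_I/n$. Since
$1/\Omega(k)=1/(\pi|k|)+O(1)$,
\[
\int_{-\pi}^\pi\frac{1-\cos kx}{\Omega(k)}\frac{dk}{2\pi}=\frac1{\pi^2}\log(1+|x|)+O(1),
\]
so that for $g$ of zero sum
\[
\mathcal E(g)=-\frac1{\pi^2}\sum_{x,y}g_xg_y\log(1+|x-y|)+O\big(\|g\|_{\ell^1}^2\big).
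\]
The average of $\log(1+|x-y|)$ is $\log r+O(1)$ over $I_i\times I_i$, and is
$\log n+O(1)$ over $I_i\times I$ and over $I\times I$. Therefore, uniformly in $i$,
\begin{equation}\label{egi}
\mathcal E(g^i)=\frac{\log q}{\pi^2}+O(1)=\frac{\beta\delta}{\pi^2}+O(1).
\end{equation}
By Theorem~\ref{gd}, each coordinate of $\zeta_i$ is sub-Gaussian with variance parameter
$\delta/\pi^2+o(1)$. This gives the first assertion.

Fix a unit vector $e$ and let $Y=q^{-1/2}(\zeta_i\cdot e)_{i\le q}$, so that
$|Y|^2=e\cdot\Sigma e$. For $b\in\R^q$ let $g^b=q^{-1/2}\sum_ib_ig^i$, and define the
symmetric matrix $\mathsf C$ by $b\cdot\mathsf Cb=\mathcal E(g^b)/\beta$. By \eqref{egi},
$\tr\mathsf C\to\delta/\pi^2$. If $|b|=1$, then $g^b$ is supported in $[1,n]$, has zero
sum, and satisfies $\|g^b\|_{\ell^2}^2\le1/n$. In particular $\|g^b\|_{\ell^1}\le1$ and
$|\hat g^b(k)|\le n|k|$. We use this bound for $|k|\le1/n$, and Parseval's identity for
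$|k|>1/n$. As $\Omega(k)\ge\pi|k|/2$, we find $\mathcal E(g^b)\le C$. Thus
$\|\mathsf C\|\le C/\beta$.

Theorem~\ref{gd} reads $\la e^{b\cdot Y}\ra\le e^{b\cdot\mathsf Cb/2}$. Integrating over a
centered Gaussian vector $b$ of covariance $2\sqrt\beta\,\Id$, we get for large $\beta$
\[
\log\big\la e^{\sqrt\beta|Y|^2}\big\ra\le-\frac12\log\det\big(\Id-2\sqrt\beta\,\mathsf C\big)
\le\sqrt\beta\,\tr\mathsf C+C\beta\|\mathsf C\|\tr\mathsf C .
\]
The last term is bounded. By Markov's inequality, the probability that
$e\cdot\Sigma e>\delta/\pi^2+\ep/2$ tends to $0$. Since $0\le\Sigma\le4\Id$, it suffices
to apply this to a fine enough finite net of unit vectors $e$.
\end{proof}

\subsection{Proof of Theorem~\ref{lower}}

Fix $T\in(0,t_*)$. For $|m|\le1$ and $t\in[0,T]$ let
\[
\Psi(m,t)=\big(u(t)-|m|^2\big)_+^3,\qquad
\psi(t)=\limsup_{\beta\to\infty}\big\la\Psi(M_{[1,n_\beta(t)]},t)\big\ra .
\]
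We have $\psi(0)=0$ because $|s_1|=1$, and we must show that $\psi(T)=0$.

Let $0\le t<t+\delta\le T$ with $\delta<\min(1,u(T))/2$. We use the notation
\eqref{defzeta}, and write $\bar u=u(t+\delta)$ and $d=(\bar u-|M|^2)_+$. The function
$\Psi$ has Lipschitz second derivatives. We expand it around $(M,t+\delta)$ and average
over $i$. The term linear in $\zeta_i$ disappears, and
$\delta|\zeta_i|\le\delta^{3/2}+|\zeta_i|^3$, so
\begin{multline}\label{taylor}
\frac1q\sum_i\Psi(M_{I_i},t)=d^3+3d^2\Big(\frac{(N-1)\delta}{\pi^2}-\tr\Sigma\Big)
+12\,d\;M\cdot\Sigma M\\
+O\Big(\delta^{3/2}+\frac1q\sum_i|\zeta_i|^3\Big).
\end{multline}
Write $M=|M|\nu$ with $|\nu|=1$. On the event $\Sigma\le(\delta/\pi^2+\ep)\Id$ we have
\[
\tr\Sigma\le(N-1)\Big(\frac\delta{\pi^2}+\ep\Big)+\nu\cdot\Sigma\nu .
\]
On this event, the first three terms on the right of \eqref{taylor} thus add up to at
least
\[
d^3+\big(12\,d\,|M|^2-3d^2\big)\,\nu\cdot\Sigma\nu-C\ep .
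\]
If $d>0$ then $|M|^2=\bar u-d$, and
\[
12\,d\,|M|^2-3d^2=12\,\bar u\,d-15\,d^2\ge-\frac{5d^3}{\bar u},
\]
because $15^2<4\cdot5\cdot12$. So the radial variance $\nu\cdot\Sigma\nu$ only costs a
multiple of $d^3$.

We take expectations in \eqref{taylor}, and use translation invariance and
Lemma~\ref{cov}. Letting $\beta\to\infty$ and then $\ep\to0$, and using $5<\pi^2$, we
obtain
\[
\psi(t)\ge\Big(1-\frac\delta{u(T)}\Big)\psi(t+\delta)-C\delta^{3/2}.
\]
With $\delta=T/k$, iterating $k$ times gives
$\psi(T)\le C\,T\,e^{2T/u(T)}\sqrt\delta$. Letting $k\to\infty$ proves the theorem. \qed

\section{Upper bound}\label{secup}

The proof of Theorem~\ref{upper} has three parts. We first use the rotation
\eqref{defF}, which vanishes outside a half-disc, to bound the mean of a block spin in
terms of $A$. Together with Lemma~\ref{split}, this gives a recursion for $a$ between
two scales. We then solve the recursion, which yields the sharp constant and a power law
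with a small exponent, and we improve this exponent to $1/2$.

\subsection{The main screening result}

\begin{pro}\label{screen}
Let $\omega:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, with
$A(n)\le\omega(n)$ for all $n$. Let $r,\ell\ge1$ and $K\ge2$, let $F,R$ be as in
\eqref{defF}, and assume that
\begin{equation}\label{kappa}
\kappa\ge\pi\int_\HH|\nabla F|^2\min\Big(1,\frac{\omega(\pi\eta)}{\pi\eta}\Big)^2
+C_0\Big(\frac{\omega(3R)}{KR}+\frac1r\Big),
\end{equation}
where $C_0$ is a large enough constant. Let $\Lambda$ be an interval containing
$[-KR,KR]\cap\Z$ and let $I\subset[-r,r]$ be an interval. Then, under any
$\mu_\Lambda^\tau$,
\[
|\la S_I\ra|^2\le\frac{\beta\kappa}{\beta\kappa+N-1}\,A(|I|)^2 .
\]
\end{pro}

\begin{proof}
Let $\Pi$ be the orthogonal projection on a plane of $\R^N$, and let
$\sigma=\mathbf 1_\Lambda\Pi s$.

\medskip\noindent{\it - Step 1: size of the harmonic extension.}
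The integral of $\sigma$ over $(w-v,w+v)$ is the average, over
$\vartheta\in[-\frac12,\frac12]$, of the sum of the $\sigma_j$ with
$|j+\vartheta-w|<v$. This sum runs over an interval of $\Z$ whose number of sites has
average $2v$. By \eqref{cons} and the properties of $\omega$, the integral has $L^2$ norm
at most $\omega(2v)$. Next,
\[
P_\eta(x)=\int_0^\infty\mathbf 1_{|x|<v}\,|P_\eta'(v)|\,dv,\qquad
\int_0^\infty|P_\eta'|=\frac1{\pi\eta},\qquad \int_0^\infty2v\,|P_\eta'(v)|\,dv=1 .
\]
The inequalities of Minkowski and Jensen, together with $|U_\sigma|\le1$, give
\begin{equation}\label{normU}
\|U_\sigma(w+i\eta)\|_2\le\min\Big(1,\frac{\omega(\pi\eta)}{\pi\eta}\Big).
\end{equation}

\noindent{\it - Step 2: the mean stiffness.}
Since $f$ vanishes outside $\Lambda$,
\[
W_f(\Pi s)=W_f(\sigma)+\sum_{|x|\le R}f(x)^2\,\sigma_x\cdot p_x,\qquad
p_x=\sum_{y\notin\Lambda}\frac{\Pi\tau_y}{(x-y)^2}.
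\]
For $|x|\le R$ we have $|p_x|\le C/(KR)$ and $|p_{x+1}-p_x|\le C/(KR)^2$. The function
$f^2$ has total variation $2$, so the deterministic sequence $f(x)^2p_x$ has total
variation at most $C/(KR)$. By Abel summation and \eqref{cons}, the expectation of the
last sum is at most $C\omega(3R)/(KR)$. Applying Lemma~\ref{loc} and \eqref{normU} to
$W_f(\sigma)$, we conclude that
\begin{equation}\label{meanW}
\la W_f(\Pi s)\ra\le\kappa .
\end{equation}

\noindent{\it - Step 3: Mermin's inequality.}
Choose an orthonormal basis of $\R^N$ such that $\la S_I\ra=b\,e_1$, and fix
$j\in\{2,\dots,N\}$. Consider the flow that rotates each $s_x$ by the angle $\ep f(x)$
from $e_1$ towards $e_j$, and let $\partial$ be the derivative along it at $\ep=0$. The
flow preserves $\prod ds_x$, so $\la\partial X\ra=\beta\la X\,\partial H_\Lambda\ra$ for
every smooth function $X$.

Since $f=1$ on $I$, the choice $X=S_I\cdot e_j$ gives
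$b=\beta\la(S_I\cdot e_j)\,\partial H_\Lambda\ra$. The choice $X=\partial H_\Lambda$
gives, with \eqref{meanW},
\[
\beta^2\la(\partial H_\Lambda)^2\ra=\beta\la\partial^2H_\Lambda\ra\le\beta\kappa .
\]
By the Cauchy--Schwarz inequality, $b^2\le\beta\kappa\la(S_I\cdot e_j)^2\ra$. As also
$b^2\le\la(S_I\cdot e_1)^2\ra$, summing over the coordinates yields
\[
b^2\Big(1+\frac{N-1}{\beta\kappa}\Big)\le\la|S_I|^2\ra\le A(|I|)^2 .\qedhere
\]
\end{proof}

\subsection{One renormalization step}

\begin{pro}\label{step}
For all $\rho,\ell\ge1$ and $K\ge2$,
\[
a\big(2K^6e^\ell\rho\big)\le\Big(\theta+\frac4K\Big)a(\rho),
\]
where $\theta\in(0,1)$ is defined by
\[
\theta^2=\frac{\beta\kappa}{\beta\kappa+N-1},\qquad
\kappa=\frac{\pi^2a(\rho)^2}\ell+\frac CK .
\]
\end{pro}

\begin{proof}
Write $a=a(\rho)$. We apply Proposition~\ref{screen} with $r=K^2\rho$ and
$\omega(n)=\min(n,an+\rho)$. We have
\[
\min\Big(1,\frac{\omega(\pi\eta)}{\pi\eta}\Big)^2\le a^2+3\sqrt{\rho/\eta},
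\qquad
\int_{\HH\cap\{|z|\ge r\}}\frac{\sqrt{\rho/\eta}}{|z|^2}=C\sqrt{\rho/r}=\frac CK .
\]
In view of \eqref{cap} and $\omega(3R)\le3R$, the stated value of $\kappa$ satisfies
\eqref{kappa}.

Let $n_1=K^2R$ and $n\ge n_1$. Cut $[1,n]$ into intervals having between $\rho$ and
$4\rho$ sites. If such an interval $I$ contains a site at distance more than $KR$ from
the complement of $[1,n]$, we move that site to the origin and obtain
$|\la S_I\ra|\le\theta a|I|$ from Proposition~\ref{screen}. The other intervals cover at
most $2KR\le2n/K$ sites, and satisfy $|\la S_I\ra|\le a|I|$. Therefore
\[
B(n)\le\Big(\theta+\frac2K\Big)an\qquad\text{for }n\ge n_1 .
\]
Now let $n\ge K^2n_1=2K^6e^\ell\rho$, and cut $[1,n]$ into intervals having between
$n_1$ and $4n_1$ sites. Lemma~\ref{split} gives
\[
A(n)\le\Big(\theta+\frac2K\Big)an+a\sqrt{4n_1n}\le\Big(\theta+\frac4K\Big)an .\qedhere
\]
\end{proof}

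\subsection{Proof of Theorem~\ref{upper}}

Let $\bb=\max(\beta,\beta_0)$, where $\beta_0\ge2$ is a large constant depending only on
$N$.

\medskip\noindent{\it - Step 1: solving the recursion.}
We choose
\[
\ell=\bb^{1/2},\qquad K=\bb^3,\qquad h=\frac{(N-1)\ell}{\pi^2\bb},\qquad
\lambda=2K^6e^\ell,
\]
and let $v_k=a(\lambda^k)^2\in(0,1]$. In Proposition~\ref{step} with $\rho=\lambda^k$,
the number $\theta$ increases if $\beta$ is replaced by $\bb$. Hence
\[
\theta^2\le\frac{v_k+C\ell/K}{v_k+C\ell/K+h}\le\frac{v_k}{v_k+h}+\frac{C}{\bb^2}.
\]
Since $h^2$ is a constant multiple of $1/\bb$, for $\beta_0$ large enough we have
$h\le1/4$ and
\[
v_{k+1}\le v_k\Big(\frac{v_k}{v_k+h}+h^2\Big).
\]
The function $\Phi(v)=v+h\log v$ is increasing and concave, so
\[
\Phi(v_{k+1})-\Phi(v_k)\le\Big(1+\frac h{v_k}\Big)(v_{k+1}-v_k)
\le-h+h^2(v_k+h)\le-h(1-2h).
\]
Since $\Phi(v_0)\le1$, we obtain for all $k\ge0$
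\begin{equation}\label{flow}
v_k+h\log v_k\le1-(1-2h)hk .
\end{equation}

To prove ii), take $k=\lfloor\log n_\beta(t)/\log\lambda\rfloor$. As $\beta\to\infty$ we
have $h\to0$ and $\log\lambda\sim\ell$, so the right-hand side of \eqref{flow} tends to
$u(t)$. Either $v_k\le h$, or $h\log v_k\ge h\log h=o(1)$. In both cases
$v_k\le u(t)_++o(1)$, and ii) follows because $a(n_\beta(t))^2\le v_k$.

\medskip\noindent{\it - Step 2: a first power law.}
For $\gamma\in(0,\frac12]$ and $\xi\ge1$, consider the property
\begin{equation}\label{power}
A(n)\le n\,(\xi/n)^\gamma\qquad\text{for all }n\ge1 .
\end{equation}
Since $A(n)\le n$, it is preserved when $\gamma$ is decreased. By \eqref{flow} we have
$\log v_k\le1/h-(1-2h)k$. Taking $k=\lfloor\log n/\log\lambda\rfloor$, we see that
\eqref{power} holds with
\[
\gamma_0=\frac{1-2h}{2\log\lambda},\qquad
\log\xi_0=\frac{(1+1/h)\log\lambda}{1-2h}.
\]
As $\log\lambda=\ell+O(\log\bb)$, these numbers satisfy
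\begin{equation}\label{start}
\frac c{\sqrt\bb}\le\gamma_0\le\frac14,\qquad
\log\xi_0\le\frac{\pi^2\bb}{N-1}+C\sqrt\bb\,\log\bb .
\end{equation}

\noindent{\it - Step 3: the mean is smaller than the fluctuation.}
We claim that \eqref{power} implies
\begin{equation}\label{Bpower}
B(n)\le C\sqrt\bb\;n\,(\xi/n)^{3\gamma/2}.
\end{equation}
Apply Proposition~\ref{screen} with $\omega(n)=\xi^\gamma n^{1-\gamma}$, $\ell=1$ and
$K=2$, so that $KR<11r$. The squared minimum in \eqref{kappa} is at most
$(\xi/\eta)^\gamma$, and $\nabla F$ is supported in $r\le|z|\le2er$. Since
$\gamma\le\frac12$, we may take $\kappa=C(\xi/r)^\gamma$. Hence, if an interval $I$ has
at most $r$ sites and lies at distance at least $11r$ from the complement of $[1,n]$,
then under any $\mu^\tau_{[1,n]}$
\[
|\la S_I\ra|\le\sqrt{\beta\kappa}\,A(|I|)\le C\sqrt\bb\;r\,(\xi/r)^{3\gamma/2}.
\]
For $j\ge5$, the sites whose distance to the complement lies in $[2^j,2^{j+1})$ can be
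cut into a bounded number of such intervals, with $r=2^{j-4}$. At most $64$ sites remain.
Summing over $j$ and using $1-3\gamma/2\ge\frac14$ gives \eqref{Bpower}.

\medskip\noindent{\it - Step 4: improving the exponent.}
Lemma~\ref{split} gives $A(2n)\le\sqrt2A(n)+2B(n)$. Thus for $k\ge k_0\ge0$
\begin{equation}\label{dyadic}
2^{-k/2}A(2^k)\le2^{k_0/2}+\sqrt2\sum_{j=k_0}^{k-1}2^{-j/2}B(2^j).
\end{equation}
By subadditivity we also have
\begin{equation}\label{binary}
A(n)\le\sum_{2^k\le n}A(2^k).
\end{equation}
Suppose that \eqref{power} holds with $\gamma\le\frac14$. We insert \eqref{Bpower} in
\eqref{dyadic} with $k_0=0$. The series grows geometrically, since
$\frac12-\frac{3\gamma}2\ge\frac18$. With \eqref{binary} we get
$A(n)\le C\sqrt\bb\,n(\xi/n)^{3\gamma/2}$. So \eqref{power} holds with $\gamma$ replaced
by $3\gamma/2$, and with $\log\xi$ increased by at most $C\gamma^{-1}\log\bb$.

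We decrease $\gamma_0$ by a factor at most $3/2$, so that $(3/2)^m\gamma_0=3/8$ for some
integer $m$, and we repeat this argument $m$ times. We reach \eqref{power} with
$\gamma=3/8$ and
\begin{equation}\label{xifinal}
\log\xi\le\log\xi_0+C\gamma_0^{-1}\log\bb .
\end{equation}

\noindent{\it - Step 5: conclusion.}
Now \eqref{Bpower} reads $B(n)\le C\sqrt\bb\,\xi^{9/16}n^{7/16}$, and the series in
\eqref{dyadic} converges. Choosing $k_0$ with $\xi\le2^{k_0}<2\xi$, we obtain
$A(2^k)\le C\sqrt{\bb\,\xi\,2^k}$ for $k\ge k_0$. The same bound is trivial for $k<k_0$.
By \eqref{binary}, $A(n)^2\le\Xi n$ with $\Xi=C\bb\xi$. The estimate \eqref{xi} follows
from \eqref{start} and \eqref{xifinal}. \qed

\section{Proof of Theorem~\ref{main1}}\label{secmain}

Here $\beta$ is fixed, $\Xi$ is given by Theorem~\ref{upper}, and we write $G=G_\beta$.

\subsection{Uniqueness of the Gibbs measure}\label{secuniq}

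Let $\Lambda=[1,n]$ and $y=1-d$ with $d\ge1$. The weights $(x-y)^{-2}$ decrease on
$\Lambda$. By Abel summation and $A(m)\le\sqrt{\Xi m}$, under any $\mu_\Lambda^\tau$,
\[
\Big\|\sum_{x\in\Lambda}\frac{s_x}{(x-y)^2}\Big\|_2
\le\sqrt\Xi\,\sum_{m\ge1}\frac{\sqrt m-\sqrt{m-1}}{(m+d-1)^2}\le C\sqrt\Xi\,d^{-3/2}.
\]
The same holds for $y=n+d$. For two boundary conditions $\tau,\tau'$, the density of
$\mu_\Lambda^\tau$ with respect to $\mu_\Lambda^{\tau'}$ is proportional to $e^E$, where
\[
E=\beta\sum_{y\notin\Lambda}(\tau_y-\tau_y')\cdot\sum_{x\in\Lambda}\frac{s_x}{(x-y)^2}.
\]
The two relative entropies therefore satisfy
\[
\Ent(\mu_\Lambda^\tau|\mu_\Lambda^{\tau'})+\Ent(\mu_\Lambda^{\tau'}|\mu_\Lambda^\tau)
=\int E\,d\mu_\Lambda^\tau-\int E\,d\mu_\Lambda^{\tau'}\le C\beta\sqrt\Xi,
\]
uniformly in the interval $\Lambda$.

Let $\mu,\mu'$ be extremal Gibbs measures, and write them as limits of
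$\mu^\tau_{[-n,n]}$ and $\mu^{\tau'}_{[-n,n]}$. Relative entropy decreases when passing
to marginals, and is weakly lower semicontinuous. So the finite-dimensional marginals of
$\mu$ and $\mu'$ have relative entropy at most $C\beta\sqrt\Xi$, and hence so do $\mu$
and $\mu'$. These measures are then not mutually singular, and so they are equal.

There is thus a single Gibbs measure. It is invariant under translations and under
$O(N)$, and it is the limit of the free measures $\mu_\Lambda^0$.

\subsection{Positivity and monotonicity of the two-point function}

Let $s_x^1$ be the first coordinate of $s_x$. Under $\mu_\Lambda^0$, condition on all the
$|s_x^1|$ and on all the other coordinates. The signs of the $s^1_x$ then form a
ferromagnetic Ising model with couplings $\beta|s_x^1||s_y^1|/(x-y)^2$. By Griffiths'
inequality, cf. \cite{ge}, the correlation of two signs decreases when all the other
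couplings are removed. Therefore
\[
\la s_0^1s_x^1\ra\ge
\Big\la|s_0^1s_x^1|\,\tanh\big(\beta|s_0^1s_x^1|/x^2\big)\Big\ra .
\]
The law of $(s_0,s_x)$ has density at least $e^{-C\beta}$ with respect to the uniform
one. Letting $\Lambda\uparrow\Z$ gives the lower bound in \eqref{decay}.

Since $(x+y)^{-2}=\int_0^\infty ve^{-vx}e^{-vy}dv$, the free measures on $[-n,n]$ and on
$[1-n,n]$ are reflection positive for $x\mapsto-x$ and $x\mapsto1-x$ respectively
\cite{fils}. In the limit, the kernels $G(x+y)$ for $x,y\ge0$, and $G(x+y-1)$ for
$x,y\ge1$, are positive semidefinite. Their $2\times2$ minors give
$G(k)^2\le G(k-1)G(k+1)$ for all $k\ge1$. A positive, bounded and log-convex sequence is
nonincreasing, which proves the monotonicity of $G$.

\subsection{Decay of the two-point function}

We need fourth moments. Define $A_4(n)$ like $A(n)$, with the $L^4$ norm.

\begin{lem}\label{four}
We have $A_4(n)\le C\sqrt{\Xi n}$ for all $n$.
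\end{lem}

\begin{proof}
For martingale differences $d_i$ adapted to a filtration $(\mathcal F_i)$, the
Burkholder--Rosenthal inequality \cite{bu} states that
\[
\Big\la\big|\textstyle\sum_id_i\big|^4\Big\ra\le
C\Big\la\big(\textstyle\sum_i\la|d_i|^2\,|\,\mathcal F_{i-1}\ra\big)^2\Big\ra
+C\textstyle\sum_i\la|d_i|^4\ra .
\]
We apply it to the decomposition \eqref{doob} below, with $k$ intervals of $n$ sites.
This gives
\[
A_4(kn)\le kB(n)+C_1\big(k^{1/2}A(n)+k^{1/4}A_4(n)\big).
\]
Fix an integer $k\ge2$ with $C_1k^{1/4}\le\frac12k^{1/2}$. Since
$B(n)\le A(n)\le\sqrt{\Xi n}$,
\[
\frac{A_4(kn)}{\sqrt{kn}}\le C\sqrt\Xi+\frac12\,\frac{A_4(n)}{\sqrt n}.
\]
This proves the lemma when $n$ is a power of $k$. The general case follows by
subadditivity.
\end{proof}

Let $r\ge1$ be an integer, and let $X$ be the product of the first coordinates of
$M_{[1,r]}$ and $M_{[3r+1,4r]}$. By rotation invariance, the monotonicity of $G$ and
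Lemma~\ref{four},
\begin{equation}\label{X}
\la X\ra\ge\frac{G(4r)}N,\qquad \|X\|_2\le\frac{C\,\Xi}r .
\end{equation}
Let $\vartheta(x)=\pi\varphi(|x|/r)$, and let $T_\pm$ rotate each $s_x$ by the angle
$\pm\vartheta(x)$ in the plane of the first two coordinates. Both maps change $X$ into
$-X$. If $\Lambda=[-2r,2r]$ and $\sigma$ is the projection of $s$ on that plane, then
\[
\frac{H_\Lambda\circ T_++H_\Lambda\circ T_-}2-H_\Lambda
=\sum_{x<y}L(x,y)\,\sigma_x\cdot\sigma_y
\le D:=\frac12\sum_{x,y}L(x,y)\,\sigma_x\cdot\sigma_y,
\]
where
\[
L(x,y)=\frac{1-\cos(\vartheta(x)-\vartheta(y))}{(x-y)^2}
\]
is extended to the diagonal by continuity. Let $X_+$ and $X_-$ be the positive and
negative parts of $X$. By a change of variables in $\Lambda$,
\[
\la X_-\ra=\big\la X_+\,e^{-\beta(H_\Lambda\circ T_\pm-H_\Lambda)}\big\ra
\]
for both signs. Averaging the two identities and using $e^{-v}\ge1-v$, we find
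$\la X_-\ra\ge\la X_+(1-\beta D)\ra$, hence
\begin{equation}\label{XD}
\la X\ra\le\beta\,\|X\|_2\,\|D\|_2 .
\end{equation}

It remains to estimate $D$. We have $L(x,y)=r^{-2}L_1(x/r,y/r)$, where $L_1$ is smooth on
$\R^2$ and does not depend on $r$. It vanishes when both variables lie outside $[-2,2]$.
When one variable lies in $[-2,2]$ and the other, $w$, is large, $L_1$ and its first
derivatives are $O(w^{-2})$, and $\partial_1\partial_2L_1=O(|w|^{-3})$. Let
$\mathcal S(v)$ be the sum of the $\sigma_x$ over $0<x\le v$ if $v\ge0$, and minus the
sum over $v<x\le0$ if $v<0$. Integrating by parts in both variables,
\[
D=\frac12\iint_{\R^2}\partial_1\partial_2L(v,w)\;\mathcal S(v)\cdot\mathcal S(w)\,dv\,dw .
\]
By Lemma~\ref{four}, $\|\mathcal S(rv)\|_4\le C\sqrt{\Xi r(1+|v|)}$. Therefore
\[
\|D\|_2\le\frac{C\,\Xi}r\iint_{\R^2}|\partial_1\partial_2L_1(v,w)|
\sqrt{(1+|v|)(1+|w|)}\,dv\,dw\le\frac{C\,\Xi}r .
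\]
With \eqref{X} and \eqref{XD}, this gives $G(4r)\le C\beta\,\Xi^2/r^2$. Since $G\le1$ is
nonincreasing, the upper bound in \eqref{decay} holds with
$C_\beta=C(1+\beta)\,\Xi^2$. The proof of Theorem~\ref{main1} is complete. \qed

\section{Appendix}

\subsection{Proof of Lemma~\ref{split}}

Cut $[1,n_1+\dots+n_k]$ into consecutive intervals $I_i$ of $n_i$ sites. Let
$\mathcal F_i$ be generated by the spins in $I_1\cup\dots\cup I_i$, with $\mathcal F_0$
trivial. For any boundary condition we write
\begin{equation}\label{doob}
\sum_iS_{I_i}=\sum_i\la S_{I_i}|\mathcal F_{i-1}\ra+\sum_id_i,\qquad
d_i=S_{I_i}-\la S_{I_i}|\mathcal F_{i-1}\ra .
\end{equation}
By the conditional form of \eqref{cons}, almost surely
\[
|\la S_{I_i}|\mathcal F_{i-1}\ra|\le B(n_i),\qquad
\la|d_i|^2\,|\,\mathcal F_{i-1}\ra\le A(n_i)^2 .
\]
The $d_i$ are martingale differences, hence orthogonal, and the lemma follows. \qed

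\subsection{Proof of the localization result, Lemma~\ref{loc}}

Let $Q(x,y)=(f(x)-f(y))/(x-y)$, with $Q(x,x)=f'(x)$.

\medskip\noindent{\it - Step 1: the inequality on the line.}
We show that for every bounded, measurable and compactly supported $\sigma:\R\to\R^N$,
\begin{equation}\label{cont}
\frac1{2\pi}\iint_{\R^2}Q(x,y)^2\,\sigma(x)\cdot\sigma(y)\,dx\,dy
\le\int_\HH|\nabla F|^2|U_\sigma|^2 .
\end{equation}
By mollification and dominated convergence we may assume that $\sigma$ is smooth. For
smooth compactly supported $\sigma,\sigma'$, Plancherel's theorem gives Douglas' formula
\[
\mathcal D(\sigma,\sigma'):=\frac1{2\pi}\iint_{\R^2}
\frac{(\sigma(x)-\sigma(y))\cdot(\sigma'(x)-\sigma'(y))}{(x-y)^2}\,dx\,dy
=\int_\HH\nabla U_\sigma\cdot\nabla U_{\sigma'} .
\]
Expanding the products shows that the left-hand side of \eqref{cont} equals
\[
\mathcal D(f\sigma,f\sigma)-\mathcal D(f^2\sigma,\sigma).
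\]
Write $U=U_\sigma$. The compactly supported function $FU$ has boundary values $f\sigma$.
By Dirichlet's principle,
\[
\mathcal D(f\sigma,f\sigma)\le\int_\HH|\nabla(FU)|^2 .
\]
The function $F^2U$ has boundary values $f^2\sigma$, and $U$ is harmonic, so
\[
\mathcal D(f^2\sigma,\sigma)=\int_\HH\nabla(F^2U)\cdot\nabla U .
\]
We obtain \eqref{cont} from the pointwise identity
\[
|\nabla(FU)|^2-\nabla(F^2U)\cdot\nabla U=|\nabla F|^2|U|^2 .
\]

\noindent{\it - Step 2: passing to the lattice.}
By \eqref{defF} and \eqref{gradF},
\[
0\le f\le1,\qquad |f'(x)|\le\frac C{r+|x|},\qquad |f''(x)|\le\frac C{(r+|x|)^2}.
\]
Let $m_-=r+\min(|x|,|y|)$ and $m_+=r+\max(|x|,|y|)$. We claim that
\[
|Q|\le\frac C{m_+},\qquad |\nabla Q|\le\frac C{m_-m_+}.
\]
If $|x-y|\le m_+/2$, this follows from $Q=\int_0^1f'(y+v(x-y))\,dv$, because
$r+|w|\ge m_+/2$ for all $w$ between $x$ and $y$. Otherwise it follows from the
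definition of $Q$ and from $\partial_xQ=(f'(x)-Q)/(x-y)$, together with the symmetric
formula for $\partial_yQ$.

Thus $|\nabla(Q^2)|\le C/(m_-m_+^2)$. This majorant changes by a bounded factor on each
unit square, and its integral over $\R^2$ is at most $C/r$. Hence, for the step function
$\sigma$ of the lemma,
\[
2W_f(\sigma)\le\sum_{x,y\in\Z}Q(x,y)^2\,\sigma_x\cdot\sigma_y
\le\iint_{\R^2}Q(x,y)^2\,\sigma(x)\cdot\sigma(y)\,dx\,dy+\frac Cr ,
\]
where the first inequality holds because the diagonal terms are nonnegative. Combining
this with \eqref{cont} proves the lemma. \qed

\end{document}
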